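\documentclass[11pt,reqno]{amsart}
\usepackage[sc]{mathpazo}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,stmaryrd}
\usepackage{tikz-cd}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\TT}{\mathbf{T}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\ML}{\mathbf{ML}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\El}{\mathsf{El}}
\newcommand{\R}{\mathsf{R}}
\newcommand{\G}{\mathsf{G}}
\newcommand{\B}{\mathsf{B}}
\newcommand{\Susp}{\mathsf{Susp}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\sSet}{\mathsf{sSet}}
\newcommand{\sem}[1]{\llbracket #1\rrbracket}
\newcommand{\tr}[1]{\lVert #1\rVert}
\newcommand{\rz}[1]{\langle #1\rangle}
\newcommand{\del}{\partial}
\newcommand{\mono}{\rightarrowtail}

\newtheorem{theorem}{Theorem}
\newtheorem*{theorem*}{Theorem}
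\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title{The completeness of classical homotopy type theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
\noindent Homotopy type theory with the axiom of choice, covers by sets, and Whitehead's principle is shown to prove exactly what set theory proves about the simplicial model. The proof constructs geometric realization inside the type theory, and shows in particular that semisimplicial types are definable there.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

The semantics of homotopy type theory usually starts from a Quillen model category and checks that its fibrations obey the type-theoretic rules. This was done for identity types in \cite{AW09}, for univalent universes in simplicial sets by Voevodsky \cite{KL21}, and for every Grothendieck $\infty$-topos by Shulman \cite{Shu19}. These are soundness theorems: what type theory proves is true of spaces.

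Awodey \cite{Awo23} went some way in the other direction, deriving the 3-for-2 axiom for Cartesian cubical sets from a fibrant univalent universe. He was led to suggest that a model of the type theory amounts to the same thing as a model category presenting a higher topos. He also pointed to higher coherences as the place where the translation between the two languages is not understood.

Consider the basic case of spaces. Is every classical theorem about homotopy types, once it can be stated in type theory, also provable there? Some classical axioms will certainly be needed, and the following three are the familiar ones.

\begin{definition}\label{def:classical}
\emph{Classical homotopy type theory} $\TT$ is type theory with a sequence of univalent universes, natural numbers and pushouts, together with the following axioms for each universe.
\begin{enumerate}
\item[(AC)] Every surjection between sets merely has a section.
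\item[(SC)] Every type is merely the codomain of a surjection from a set.
\item[(WP)] Every $\infty$-connected type is contractible.
\end{enumerate}
\end{definition}

These axioms make the sets of $\TT$ into a model of ZFC, so one can develop the theory of Kan complexes there. The difficulty is to connect it with the \emph{types}. To form the geometric realization of a simplicial set one apparently has to specify an infinite hierarchy of coherences, and the language offers no evident way to do that. The same obstacle prevents the naive definition of semisimplicial types, and the interpretation of type theory in itself \cite{Shu14}. The existing remedies enlarge the language, for instance by a strict equality \cite{ACKS} or by new modalities \cite{KS25}.

We show that in $\TT$ the obstacle disappears, and that no further axiom is missing. Let $\ZZ$ be ZFC with constants $\kappa_0<\kappa_1<\cdots$ for inaccessible cardinals, and write $\sem{A}$ for the Kan complex interpreting a closed type $A$.

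\begin{theorem*}
\begin{enumerate}
\item In $\TT$ one can define a realization functor $\R$, and prove that it is an equivalence from the homotopy category of simplicial sets to that of types.
\item For each closed type $A$, the theory $\TT$ proves $\tr{A\simeq\R\sem{A}}$.
\item For each closed type $A$, the theory $\TT$ proves $\tr{A}$ if and only if $\ZZ$ proves that $\sem{A}$ is non-empty.
\end{enumerate}
\end{theorem*}

Thus a classical proof can always be converted into a synthetic one, whatever manifolds, operads or $\infty$-categories it may use. The theorem also produces a definition of semisimplicial types in $\TT$ (Corollary \ref{cor:sst}). And it confirms Awodey's suggestion for the well-pointed models of $\TT$: each one is presented by a Quillen model category, namely its own simplicial sets (Theorem \ref{thm:categoricity}).

The idea is that one kind of infinite coherence is available for free. For a group $H$, the classifying type $\B H$ may have cells in every dimension, but it is specified by a finite amount of structure, because it is a $1$-type. Kan and Thurston \cite{KT76} showed that classifying spaces of groups already exhibit the homology of all connected spaces. Following their method, we replace each simplex by an acyclic groupoid. The gluing can then be done strictly, in groupoids, after which a single pushout of types removes the unwanted fundamental groups.

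The ingredients have several sources. The acyclic simplices come from \cite{KT76,BDH80,Mau81}, and the labelling of simplices in Section \ref{sec:realization} is Segal's \cite{Seg68}. Acyclic types were studied in type theory in \cite{BdJR}, and the asphericity theorem that we need was proved there by W\"arn \cite{War24}. The descent argument of Section \ref{sec:approx} is a standard one (cf.\ \cite{Rez98}), as is the use of an approximation property \cite{Cis19}. To pass from $\infty$-categories back to syntax we use the internal language theorem for locally cartesian closed $\infty$-categories \cite{Che25,IL26}. That theorem compares type theories with $\infty$-categories in general. What is new here is that three axioms suffice to single out the $\infty$-category of spaces, relative to its sets.

Section \ref{sec:theory} fixes the theory. Sections \ref{sec:acyclic}--\ref{sec:approx} take place inside it. They construct the acyclic simplices and the functor $\R$, and prove part (1) of the theorem. Section \ref{sec:models} steps outside to identify the well-pointed models, and Section \ref{sec:completeness} deduces parts (2) and (3).

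Two limits should be noted. We claim nothing in the absence of the classical axioms. Also, the universes of $\TT$ are closed under the type formers only up to equivalence, and its inductive types compute only up to paths. Everything provable in $\TT$ is provable in the system of \cite{HoTT} with the same three axioms. But parts (2) and (3) concern types in the language of $\TT$, and not those whose very formation depends on the extra definitional equalities of that system.

\section{Classical homotopy type theory}\label{sec:theory}

Let $\ML$ be intensional Martin-L\"of type theory with unit, $\Sigma$-, identity and $\Pi$-types and function extensionality, as in \cite{KL18}. Its models are contextual categories with the corresponding structure. Add closed types $\U_i$ and families $\El_i$ over them, for $i=0,1,\dots$. A type $X$ is \emph{$i$-small} if
\[
\textstyle\sum_{a:\U_i}(\El_i\,a\simeq X)
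\]
is inhabited. The theory $\TT$ has constants for the following axioms.
\begin{enumerate}
\item[(U1)] Each family $\El_i$ is univalent.
\item[(U2)] The $i$-small types are closed under the type formers of $\ML$.
\item[(U3)] The type $\U_i$ and all $i$-small types are $(i+1)$-small.
\item[(U4)] There are an $i$-small empty type, an $i$-small type of natural numbers, and $i$-small pushouts of $i$-small spans, with their universal properties relative to each $\U_j$.
\end{enumerate}
To these we add (AC), (SC) and (WP) for each $\U_i$. Given the preceding ones, every axiom is a proposition. We suppress $\El$ and reason informally as in \cite{HoTT}; ``merely'' refers to the propositional truncation $\tr{-}$.

\subsection*{Background.}

The following results do not need the classical axioms.
\begin{enumerate}
\item[(B1)] Truncations exist and preserve smallness, and a locally small type covered by a small type is small \cite{Rij17}.
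\item[(B2)] Pushouts, sequential colimits and sums commute with one another. Pushouts and sequential colimits satisfy \emph{descent}: for a map of diagrams whose naturality squares are cartesian, the squares comparing it with the map of colimits are also cartesian. Sequential colimits of $n$-types are $n$-types \cite{Rij19,SvDR20}.
\item[(B3)] The pushout of a span of $1$-types along $0$-truncated maps is a $1$-type, and the two maps into it are $0$-truncated \cite{War24}. A map of $1$-types is $0$-truncated just if it is injective on each set of paths.
\item[(B4)] Eilenberg--Mac\,Lane types $K(M,n)$ exist for variable $n$, are determined functorially by $M$, and take short exact sequences to fiber sequences \cite{BvDR18,vD18}.
\end{enumerate}
By (AC) the law of excluded middle holds \cite[\S10.1]{HoTT}. We also have choice for arbitrary types, in the following forms.

\begin{lemma}\label{lem:choice}
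\begin{enumerate}
\item A product of merely inhabited types indexed by a set is merely inhabited.
\item Let $P$ be a type-valued relation on a type $A$, such that $\sum_b P(a,b)$ is merely inhabited for all $a$. Then each $a_0:A$ merely extends to a sequence $(a_k)$ equipped with elements of $P(a_k,a_{k+1})$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (1), cover the total type by a set and split the resulting surjection onto the index set. For (2), take a surjection $q:S\to A$ from a set, with some $s_0$ over $a_0$. By (1) there is merely a function assigning to each $s$ an $s'$ and an element of $P(qs,qs')$. Iterate it.
\end{proof}

Applying (1) to identity types shows that homotopy groups commute with products indexed by sets.

\subsection*{Sets and the simplicial interpretation.}

Let $V_i$ be the cumulative hierarchy built from the $i$-small sets. It can be presented as the set of pointed, accessible, well-founded extensional relations on such sets. It satisfies ZFC (cf.\ \cite[\S10.5]{HoTT}), and it is a Grothendieck universe $V_{\kappa_i}$ in $V_{i+1}$. By the well-ordering theorem, every $i$-small set is merely the set of elements of a member of $V_i$. We may therefore use classical results about groups and simplicial sets within $\TT$. In particular, the category $\sSet_i$ of $i$-small simplicial sets has the Kan--Quillen model structure.

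In set theory, the Kan fibrations with $\kappa_n$-small fibers give a model $\KK_n$ of $\ML$ \cite{KL21}. For $i<n$ we interpret $\El_i$ in it as the universal fibration with $\kappa_i$-small fibers. The axioms at these levels are then satisfied (Appendix A). So a closed type $A$ involving only these levels has an interpretation $\sem{A}_n$, and similarly for a context.

The construction of the model involves some choices, which we collect into a single parameter. Statements about $\sem{-}_n$ are asserted for every value of this parameter. Inside $\TT$ the construction is carried out in $V_{n+1}$, where such a value merely exists.

\section{Acyclic simplices}\label{sec:acyclic}

Throughout Sections \ref{sec:acyclic}--\ref{sec:approx} we work in $\TT$, in a fixed but arbitrary universe.

By a \emph{groupoid} we mean one with a set of objects, so that groupoids and functors form an ordinary cocomplete category. A groupoid $H$ has a classifying $1$-type $\B H$, its Rezk completion, which is small by (B1). Paths in $\B H$ between objects of $H$ are the arrows of $H$. For any $1$-type $Y$, maps $\B H\to Y$ are the same as functors from $H$ to the points and paths of $Y$.

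\begin{lemma}\label{lem:amalgam}
The functor $\B$ preserves coproducts and colimits of sequences. Suppose moreover that
\[
\begin{tikzcd}
H_0 \ar[r] \ar[d] & H_1 \ar[d]\\
H_2 \ar[r] & H
\end{tikzcd}
\]
is a pushout of groupoids, where both functors out of $H_0$ are faithful and $H_0\to H_1$ is injective on objects. Then $\B$ takes it to a pushout of types, and both functors into $H$ are faithful.
\end{lemma}
\begin{proof}
In each case the set of objects of the colimit is also the colimit of the sets of objects as types. The arrows of the colimit are presented by those of the given groupoids. Comparing functors into an arbitrary $1$-type, we see that $\B$ of the colimit is the $1$-truncation of the colimit of types. The latter is already a $1$-type by (B2) and (B3), and (B3) also gives the faithfulness.
\end{proof}

\subsection*{Acyclic groups.}

A group $H$ is \emph{acyclic} if its integral homology, in the algebraic sense, vanishes in positive degrees. Then so does its cohomology with any trivial coefficients. Every group $H$ embeds in an acyclic group $C(H)$, by an explicit construction \cite{KT76,BDH80}.

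\begin{lemma}\label{lem:acyclic}
If $H$ is an acyclic group, then the suspension $\Susp\,\B H$ is contractible.
\end{lemma}
\begin{proof}
An $H$-module $M$ is a family of abelian groups $M_b$ over $b:\B H$. Put
\[
h^n(M)=\big\lVert\,\textstyle\prod_{b:\B H}K(M_b,n)\,\big\rVert_0 .
\]
By (B4) this is a cohomological $\delta$-functor, with $h^0(M)=M^H$.

Every module embeds in a coinduced one, of the form $M_b=N^{(b=*)}$. For such a module we have $K(M_b,n)\simeq K(N,n)^{(b=*)}$ by Lemma \ref{lem:choice}, since $b=*$ is a set. The product over $b$ is then $K(N,n)$, so $h^n(M)=0$ for $n>0$. Thus $h^*$ is effaceable, and so agrees with algebraic group cohomology. In particular it vanishes in positive degrees on trivial modules.

It follows that $S=\Susp\,\B H$ has no cohomology in degrees $\geq2$. It is simply connected because $\B H$ is connected. If it is $n$-connected, with $n\geq1$, then $\tr{S}_{n+1}=K(\pi,n+1)$ for $\pi=\pi_{n+1}S$. The truncation map is a cohomology class, hence null, and so $\pi=0$. By induction $S$ is $\infty$-connected. Now apply (WP).
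\end{proof}

\subsection*{The groupoid of a semisimplicial set.}

In the rest of this section $\Delta^m$ denotes the representable \emph{semi}simplicial set. A strict functor $m\mapsto K_m$ from the semisimplex category to groupoids extends to a colimit-preserving functor
\[
\G:\{\text{semisimplicial sets}\}\longrightarrow\{\text{groupoids}\},\qquad \G\Delta^m=K_m .
\]
The groupoid $\G\del\Delta^m$ depends only on the $K_j$ with $j<m$. To extend such a functor to dimension $m$, it suffices to give a groupoid $K_m$ and a functor $\G\del\Delta^m\to K_m$.

\begin{definition}\label{def:K}
Let $E_m$ be the groupoid with objects $0,\dots,m$ and exactly one arrow between any two. Put $K_0=E_0$ and $K_1=E_1$. For $m\geq2$ the groupoid $\G\del\Delta^m$ is connected and has objects $0,\dots,m$. The edges out of $0$ identify it with $H\times E_m$, where $H$ is its vertex group at $0$. Put
\[
K_m=C(H)\times E_m ,
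\]
with the evident functor $\G\del\Delta^m\to K_m$.
\end{definition}

Thus for every $m$ the functor $\G\del\Delta^m\to K_m$ is faithful and injective on objects, and $\Susp\,\B K_m$ is contractible.

Call a semisimplicial set $Z$ \emph{nonsingular} if the vertices of each simplex are distinct, so that every map $\Delta^m\to Z$ is monic.

\begin{lemma}\label{lem:faithful}
If $Z$ is nonsingular and $Y\subseteq Z$, then $\G Y\to\G Z$ is faithful.
\end{lemma}
\begin{proof}
Since $\G$ preserves filtered colimits, we may assume that $Z$ is finite. We use induction on the number of its simplices. If $Y\neq Z$, take a simplex $z\notin Y$ of maximal dimension $m$. Removing it leaves a subobject $Z'\supseteq Y$, with
\[
Z=Z'+_{\del\Delta^m}\Delta^m
\]
and $\del\Delta^m\to Z'$ monic. By induction $\G Y\to\G Z'$ and $\G\del\Delta^m\to\G Z'$ are faithful. By Lemma \ref{lem:amalgam}, so is $\G Z'\to\G Z$.
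\end{proof}

Say that a functor into types is \emph{cellular} if it preserves coproducts, pushouts along monomorphisms, and unions of sequences of monomorphisms. For a functor on nonsingular semisimplicial sets, this refers to those colimits that are again nonsingular.

\begin{proposition}\label{prop:BG}
The functor $\B\G$ is cellular on nonsingular semisimplicial sets.
\end{proposition}
\begin{proof}
Coproducts and unions are covered by Lemma \ref{lem:amalgam}. So is a pushout of $\coprod\del\Delta^m\mono\coprod\Delta^m$ with nonsingular result, because each attaching map is monic and Lemma \ref{lem:faithful} applies.

Now take a pushout $Z'=Z+_YY'$ with $Y\mono Y'$ monic. Let $Y_m$ be the union of $Y$ with the $m$-skeleton of $Y'$, and put $Z_m=Z+_YY_m$. Both $Y_{m-1}\to Y_m$ and $Z_{m-1}\to Z_m$ are pushouts of the same map $\coprod\del\Delta^m\to\coprod\Delta^m$, and $\B\G$ preserves these two pushouts. By the pasting law it takes
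\[
\begin{tikzcd}
Y_{m-1} \ar[r] \ar[d] & Y_m \ar[d]\\
Z_{m-1} \ar[r] & Z_m
\end{tikzcd}
\]
to a pushout. Paste these squares together and pass to the colimit over $m$.
\end{proof}

\section{The realization functor}\label{sec:realization}

Each $m$-simplex of a semisimplicial set $Z$ gives a functor $K_m\to\G Z$. We cone off all of them at once.

\begin{definition}\label{def:rz}
For nonsingular $Z$, let $\rz{Z}$ be the following pushout of types.
\begin{equation}\label{eq:span}
\begin{tikzcd}
\sum_{m}Z_m\times\B K_m \ar[r] \ar[d] & \B\G Z \ar[d]\\
\sum_m Z_m \ar[r] & \rz{Z}
\end{tikzcd}
\end{equation}
\end{definition}

\begin{remark}\label{rem:coherence}
This is where the coherence problem is avoided. The span in \eqref{eq:span} is obtained by applying $\B$ to a span of groupoids that is strictly functorial in $Z$. Since its terms are $1$-types, its functoriality is described by finitely many coherences. Taking the pushout therefore sends commutative triangles, squares, prisms and cubes of semisimplicial sets to commutative diagrams of types of the same shapes. The inductions below use only these fixed shapes, and sequences of them. We never need a diagram of types whose dimension depends on a variable.
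\end{remark}

\begin{lemma}\label{lem:simplex}
The functor $\rz{-}$ is cellular, and each $\rz{\Delta^m}$ is contractible.
\end{lemma}
\begin{proof}
All three terms of the span are cellular in $Z$. For $\B\G Z$ this is Proposition \ref{prop:BG}. For the other two it holds because the colimits in question, taken in sets, are also colimits of types. So the pushout is cellular by (B2).

For $Z=\Delta^m$, form the pushout one simplex at a time, starting with the top one. Its summand maps to $\B\G\Delta^m=\B K_m$ by the identity, so this first step gives a contractible type. Each proper face of dimension $j$ then attaches a copy of $\Susp\,\B K_j$ at one of its poles. These suspensions are contractible.
\end{proof}

A finite simplicial complex $L$ is a \emph{cone} with apex $v\in L$ if $\sigma\cup\{v\}\in L$ whenever $\sigma\in L$.

\begin{lemma}\label{lem:cone}
Let $F$ be a functor into types, defined on the subcomplexes of a finite cone $L$. Suppose that it takes simplices to contractible types and unions of two subcomplexes to pushouts. Then $F(L)$ is contractible.
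\end{lemma}
\begin{proof}
We use induction on the number of simplices. If $L$ is not just its apex $v$, take a maximal simplex $\tau$. It contains $v$, and $\sigma=\tau\setminus\{v\}$ is a proper face of no simplex other than $\tau$. Removing $\sigma$ and $\tau$ leaves a smaller cone $L'$. Then $L$ is the union of $L'$ and the full simplex on $\tau$, and their intersection is also a smaller cone. So $F(L)$ is a pushout of contractible types.
\end{proof}

\subsection*{Simplicial sets.}

From now on $\Delta^n$ is again the simplicial set. For a simplicial set $X$, define a semisimplicial set $X^\sharp$ by
\[
X^\sharp_m=X_m\times\{(i_0<\dots<i_m)\in\N^{m+1}\},
\]
with faces taken in both factors. The labels $i_k$ make it nonsingular. The functor $X\mapsto X^\sharp$ preserves colimits and monomorphisms.

\begin{definition}\label{def:R}
The \emph{realization} of a simplicial set $X$ is the type $\R X=\rz{X^\sharp}$.
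\end{definition}

The definition is the same in every universe, and $\R X$ is $i$-small if $X$ is.

\begin{proposition}\label{prop:R}
\begin{enumerate}
\item The functor $\R$ is cellular, and each $\R\Delta^n$ is contractible.
\item It takes weak equivalences to equivalences.
\item The vertices of $X$ induce a bijection $\pi_0X\cong\tr{\R X}_0$.
\end{enumerate}
\end{proposition}
\begin{proof}
(1) Cellularity follows from Lemma \ref{lem:simplex}. The simplices of $(\Delta^n)^\sharp$ are the chains in the set $[n]\times\N$, where
\[
(a,i)<(b,j)\quad\text{iff}\quad a\leq b\ \text{ and }\ i<j .
\]
This poset is the increasing union of the finite posets
\[
P_k=\{(a,i)\mid i<k\}\cup\{(n,k)\}.
\]
Each $P_k$ has a greatest element, so its complex of chains is a cone. By Lemmas \ref{lem:simplex} and \ref{lem:cone}, $\R\Delta^n$ is a sequential colimit of contractible types.

(2) A horn is a cone, so $\R$ inverts the horn inclusions by (1) and Lemma \ref{lem:cone}. Every trivial cofibration is a retract of a countable composite of pushouts of coproducts of these. So $\R$ inverts the trivial cofibrations, and hence all weak equivalences by Ken Brown's lemma.

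(3) The map is well defined because $\R\Delta^0$ and $\R\Delta^1$ are contractible. Both sides, as set-valued functors, preserve coproducts, pushouts along monomorphisms and unions of sequences, and they agree on simplices. Use induction over the skeleta.
\end{proof}

\section{The approximation property}\label{sec:approx}

To compare homotopy groups we first show that $\R$ preserves fiber sequences. Let $p:E\to X$ be a Kan fibration. For $u:X'\to X$, consider the square
\begin{equation*}\tag{$\square_u$}
\begin{tikzcd}
\R(u^*E) \ar[r] \ar[d] & \R E \ar[d]\\
\R X' \ar[r] & \R X .
\end{tikzcd}
\end{equation*}

\begin{proposition}\label{prop:fiber}
For every vertex $x:\Delta^0\to X$, the square $\square_x$ is cartesian.
\end{proposition}
\begin{proof}
Call $p$ \emph{good} if this holds. The vertices of $X'$ cover $\R X'$ by Proposition \ref{prop:R}(3), and a square is cartesian just if it induces equivalences on fibers. Hence:
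\begin{enumerate}
\item[($*$)] If $u^*p$ is good, then $\square_u$ is cartesian if and only if $\square_{ux'}$ is cartesian for every vertex $x'$ of $X'$.
\end{enumerate}
A fibration over $\Delta^n$ is good, because the inclusion of each fiber is a weak equivalence and $\R\Delta^n$ is contractible. Coproducts of good fibrations are good.

We show by induction on $n$ that $p$ is good whenever $\dim X\leq n$. The case $n=0$ has just been covered. For $n>0$, write $X$ as a pushout
\[
\begin{tikzcd}
\coprod\del\Delta^n \ar[r,tail] \ar[d] & \coprod\Delta^n \ar[d]\\
X^- \ar[r,tail,"u"] & X ,
\end{tikzcd}
\]
where $X^-$ is the $(n-1)$-skeleton. Pull $p$ back over this square, and apply $\R$ to the resulting cube. Its top and bottom are pushouts, since pullback along $p$ preserves colimits and monomorphisms. The fibrations over the three corners other than $X$ are good. So by ($*$) the two sides of the cube adjacent to $\coprod\del\Delta^n$ are cartesian. By descent $\square_u$ is cartesian. Since $X^-$ contains all the vertices, $p$ is good by ($*$).

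For arbitrary $X$, apply ($*$) and descent in the same way to the sequence of skeleta.
\end{proof}

For a Kan complex $Y$ with a vertex $y$, the path fibration gives a pullback square
\begin{equation}\label{eq:loop}
\begin{tikzcd}
\Omega Y \ar[r] \ar[d] & PY \ar[d]\\
\Delta^0 \ar[r,"y"] & Y
\end{tikzcd}
\end{equation}
of Kan complexes, with $PY$ contractible. Its realization is cartesian by Proposition \ref{prop:fiber}, and has two contractible corners.

\begin{corollary}\label{cor:conservative}
If $\R f$ is an equivalence, then $f$ is a weak equivalence.
\end{corollary}
\begin{proof}
We may assume that $f$ is a map of Kan complexes. For each base point it induces a map between the squares \eqref{eq:loop}, so $\R(\Omega f)$ is also an equivalence. By induction, so is $\R(\Omega^nf)$ for every $n$. Hence $\pi_0(\Omega^nf)$ is bijective by Proposition \ref{prop:R}(3).
\end{proof}

The boundary $\del\Delta^{n+1}$ is the union of a horn $\Lambda$ and a face $\Delta^n$, which meet in $\del\Delta^n$. So $\R\del\Delta^{n+1}$ is the suspension of $\R\del\Delta^n$, and by induction $\R\del\Delta^n$ is the $(n-1)$-sphere.

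\begin{lemma}\label{lem:spheres}
Let $Y$ be a Kan complex. Every map $g:\R\del\Delta^n\to\R Y$ is merely equal to $\R f$ for some $f:\del\Delta^n\to Y$.
\end{lemma}
\begin{proof}
We use induction on $n$, for all $Y$ at once. For $n\leq1$ the claim follows from Proposition \ref{prop:R}(3). Let $n\geq1$ and $S=\R\del\Delta^n$, and consider
\[
g:\Susp\,S\simeq\R\del\Delta^{n+1}\longrightarrow\R Y .
\]
Since $S$ is inhabited, both poles are merely sent to one and the same vertex $y$ of $Y$. So $g$ is induced by a map from $S$ to the loops of $\R Y$ at $y$. Since the realization of \eqref{eq:loop} is cartesian, this means that $g$ is the map induced on pushouts by that square and some $v:S\to\R(\Omega Y)$.

By induction we may assume that $v=\R f'$, with $f':\del\Delta^n\to\Omega Y$. As $PY$ is a contractible Kan complex, $\del\Delta^n\to PY$ extends over $\Delta^n$. Together with $\Lambda\to\Delta^0$, this gives a map of squares from
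\[
\begin{tikzcd}
\del\Delta^n \ar[r] \ar[d] & \Delta^n \ar[d]\\
\Lambda \ar[r] & \del\Delta^{n+1}
\end{tikzcd}
\]
to \eqref{eq:loop}. Let $f:\del\Delta^{n+1}\to Y$ be its last component. Realizing the cube shows that $\R f$ is also the map induced by $v$. So $\R f=g$.
\end{proof}

\begin{proposition}[Approximation]\label{prop:approx}
Let $X$ be an $i$-small simplicial set, $A$ an $i$-small type, and $g:\R X\to A$ any map. There merely exist a monomorphism $X\mono Y$ in $\sSet_i$ and an equivalence $\R Y\simeq A$ extending $g$.
\end{proposition}
\begin{proof}
We first claim that there are merely a monomorphism $X\mono X'$ into a Kan complex, and an extension $g':\R X'\to A$ of $g$, with the following property.
\begin{enumerate}
\item[($\dagger$)] For each $f:\del\Delta^n\to X$ and $a:A$, each lift of $\R f$ to the fiber of $g$ over $a$ becomes merely constant in the fiber of $g'$ over $a$.
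\end{enumerate}
Indeed, let $D_n$ be the type of triples $(f,a,h)$, where $h$ is a homotopy from $g\circ\R f$ to the constant map at $a$. By (SC) and Lemma \ref{lem:choice}, we may choose surjections $S_n\to D_n$ from $i$-small sets. Attach an $n$-simplex to $X$ along $f$ for each element of $S_n$. Since $\R$ preserves this pushout and $\R\Delta^n$ is contractible, the data $a$ and $h$ specify an extension of $g$. It satisfies ($\dagger$) for the triples coming from $S_n$, and hence for all, because the condition is a proposition. Finally take a Kan replacement, which does not change the realization.

By Lemma \ref{lem:choice}(2) we can iterate this step to get
\[
X\mono X'\mono X''\mono\cdots .
\]
The union $Y$ is a Kan complex, and $\R Y$ is the colimit of the realizations. So we obtain $g_\infty:\R Y\to A$.

Consider a map from the sphere $\R\del\Delta^n$ to a fiber of $g_\infty$, where $n\geq0$. By Lemma \ref{lem:spheres}, its projection to $\R Y$ is merely of the form $\R f$. Since $\del\Delta^n$ is finite, $f$ factors through some stage of the sequence. So the given map is merely constant, by ($\dagger$). Thus every fiber of $g_\infty$ is $\infty$-connected, and $g_\infty$ is an equivalence by (WP).
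\end{proof}

\begin{theorem}\label{thm:internal}
The following are provable in $\TT$, for each $i$.
\begin{enumerate}
\item Every $i$-small type is merely equivalent to $\R X$ for some $X\in\sSet_i$.
\item For $X,Y\in\sSet_i$ with $Y$ a Kan complex, realization is a bijection
\[
[X,Y]\;\cong\;\tr{\R X\to\R Y}_0
\]
on the set of simplicial homotopy classes of maps.
\end{enumerate}
\end{theorem}
\begin{proof}
For (1), apply Proposition \ref{prop:approx} to the empty simplicial set.

The map in (2) is well defined because $\R$ inverts $X\times\Delta^1\to X$. Suppose that $j:Y\mono Q$ is a monomorphism and $g:\R Q\to\R Y$ is a retraction of $\R j$. We claim that $g$ is merely $\R r$ for some retraction $r$ of $j$. By approximation, $g$ extends to an equivalence $e:\R Q'\simeq\R Y$ for some $Q\mono Q'$. Then $Y\mono Q'$ is inverted by $\R$, so it is a trivial cofibration by Corollary \ref{cor:conservative}. As $Y$ is Kan, it has a retraction $r'$. Both $\R r'$ and $e$ are inverse to the equivalence $\R Y\to\R Q'$, so they agree. Let $r$ be the restriction of $r'$.

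Taking $Q=X+Y$ gives surjectivity. For injectivity, given $f_0,f_1:X\to Y$, take
\[
Q=Y+_{X\times\del\Delta^1}(X\times\Delta^1).
\]
A path $\R f_0=\R f_1$ determines a retraction $\R Q\to\R Y$. So there is a retraction $Q\to Y$, which is a homotopy from $f_0$ to $f_1$.
\end{proof}

\section{The well-pointed models}\label{sec:models}

We now argue externally. For a model $\CC$ of $\ML$, let $\CC_\infty$ be its localization at the homotopy equivalences. This is a locally cartesian closed $\infty$-category \cite{Kap17}.

\begin{definition}\label{def:wp}
A model of $\TT$ is \emph{well-pointed} if the empty type has no closed term and, for each closed type $X$, one of $X$ and $\neg X$ has a closed term.
\end{definition}

In such a model, a closed type has a closed term whenever its truncation does. By excluded middle, a family of propositions over a closed type then has a section if and only if it is inhabited at every closed term.

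\begin{lemma}\label{lem:henkin}
A closed proposition that is inhabited in all well-pointed models is provable in $\TT$.
\end{lemma}
\begin{proof}
Suppose that $P$ is not provable. By excluded middle we can consistently add a constant of type $\neg P$. Now run through all the closed types $X$ of the successively enlarged language, in a sequence of length $\omega$. Add a constant of type $X$ whenever this is consistent. If it is not, abstracting the constant gives a term of $\neg X$. The term model of the union is well-pointed and refutes $P$.
\end{proof}

Fix a well-pointed model $\MM$ and a number $n$. Restricting to the $n$-small types gives a model $\MM_n$ of $\ML$, which contains $\U_i$ and $\El_i$ for $i<n$.

The closed terms of $V_{n+1}$, modulo provable equality in $\MM$, form a first-order structure $\mathfrak{V}$. By induction on formulas, a sentence is true in $\mathfrak{V}$ just if the corresponding proposition is inhabited in $\MM$. So $\mathfrak{V}$ is a model of ZFC, possibly nonstandard, with inaccessibles $\kappa_0,\dots,\kappa_n$.

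Let $\mathcal{S}$ be the category of its $\kappa_n$-small simplicial sets. The model category axioms are first-order, so $\mathcal{S}$ is a Quillen model category with finite limits and colimits. Let $\KK$ be the simplicial model $\KK_n$ as constructed in $\mathfrak{V}$, with contexts of standard length. As a category it is equivalent to the Kan complexes in $\mathcal{S}$, and its equivalences are the homotopy equivalences. Hence $\KK_\infty\simeq\mathcal{S}_\infty$.

\begin{theorem}\label{thm:categoricity}
Realization induces an equivalence of $\infty$-categories
\[
\Phi:\KK_\infty\simeq\mathcal{S}_\infty\xrightarrow{\ \sim\ }(\MM_n)_\infty .
\]
For each $i<n$, it takes the universal family of $\KK$ at level $i$ to a map equivalent to the universal family of $\MM$ at level $i$.
\end{theorem}
\begin{proof}
Choose closed terms representing the objects and maps of $\mathcal{S}$. Maps between simplicial sets form a set, so each equation between maps in $\mathcal{S}$ is witnessed by a unique path. The span \eqref{eq:span} for $X^\sharp$ is therefore a pseudofunctor of $X\in\mathcal{S}$, with values in spans in the $(2,1)$-category of closed $n$-small $1$-types. This $(2,1)$-category is the full subcategory of $(\MM_n)_\infty$ on the $1$-truncated objects.

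Pushouts of types are pushouts in $(\MM_n)_\infty$, since mapping spaces there are the spaces of points of function types. Taking pushouts thus gives a functor of $\infty$-categories
\[
\mathcal{S}\longrightarrow(\MM_n)_\infty,\qquad X\mapsto\R X .
\]
By Proposition \ref{prop:R} it inverts weak equivalences, and it preserves the initial object and pushouts along cofibrations. So it induces a functor $\Phi$ on $\mathcal{S}_\infty$ that preserves finite colimits \cite[\S7.5]{Cis19}.

By Theorem \ref{thm:internal} and well-pointedness, $\Phi$ induces an equivalence of homotopy categories. A functor between finitely cocomplete $\infty$-categories that preserves finite colimits and has this property is an equivalence \cite[\S7.6]{Cis19}.

Now let $i<n$. In either model, the assertion that a type is $i$-small is a proposition. So a map is a pullback of the universal family at level $i$ just if its fibers over all global points are $i$-small. In $\MM$ this follows from well-pointedness. In $\KK$ it holds because a Kan fibration with contractible fibers has a section. By Theorem \ref{thm:internal} at level $i$, the equivalence $\Phi$ preserves and reflects $i$-smallness of objects. Hence the two universal families classify corresponding maps. Both are univalent, so each is terminal in the $\infty$-category of the maps that it classifies and the cartesian squares between them \cite{GK17}. They therefore correspond under $\Phi$.
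\end{proof}

\section{The completeness theorem}\label{sec:completeness}

It remains to see that the meaning of a type depends only on the $\infty$-category and its universes. For this we use the following result. It was conjectured in \cite{KL18}, and is established in \cite{Che25} and, following \cite{NU22}, in \cite[\S5.6]{IL26}. A morphism of models is called a \emph{weak equivalence} if it induces an equivalence of $\infty$-categories.

\begin{theorem}[Internal language theorem]\label{thm:IL}
The functor $\CC\mapsto\CC_\infty$ induces an equivalence from the localization of the category of models of $\ML$ at the weak equivalences to the $\infty$-category of small locally cartesian closed $\infty$-categories and functors preserving that structure.
\end{theorem}

By a \emph{frame} in a model $\CC$ we mean a choice of closed types $\U_i$ and families $\El_i$ over them, for $i<n$, subject to no axioms. Let $\Gamma$ be a context in $\ML$ extended by these type constants. A frame gives an interpretation of $\Gamma$, which we regard as a finite tower of maps in $\CC_\infty$.

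\begin{lemma}\label{lem:invariance}
Let $\CC$ and $\DD$ be models of $\ML$ with frames. Let $\Phi:\CC_\infty\simeq\DD_\infty$ be an equivalence taking each family of the first frame to a map equivalent to the corresponding family of the second. Then $\Phi$ takes the interpretation of $\Gamma$ in $\CC$ to a tower equivalent to its interpretation in $\DD$.
\end{lemma}
\begin{proof}
Suppose first that $\CC=\DD$ and $\Phi$ is the identity. By \cite{KL18} there is a model $\CC^{\mathsf{Eqv}}$ of $\ML$ whose types are spans of equivalences in $\CC$, with two projections to $\CC$ that are morphisms of models. The two equivalent frames are the projections of a single frame in $\CC^{\mathsf{Eqv}}$. The interpretation of $\Gamma$ there is the required equivalence.

In general, Theorem \ref{thm:IL} shows that $\Phi$ is induced, up to natural equivalence, by a zigzag of morphisms of models in which the backward ones are weak equivalences. A morphism takes a frame to a frame, and preserves the interpretation of $\Gamma$. Along a weak equivalence every frame lifts up to equivalence, since every map of $\infty$-categorical objects in a model is equivalent to a family over a closed type. So we can transport the frame of $\CC$ along the zigzag. We use the first case at each backward step, and once more at the end.
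\end{proof}

\begin{theorem}[Reflection]\label{thm:reflection}
Let $A$ be a closed type of $\TT$ involving only levels below $n$. Then
\[
\TT\;\vdash\;\tr{A\simeq\R\sem{A}_n}.
\]
Likewise, for a context $\Gamma$, the theory $\TT$ proves that the tower of types $\Gamma$ is merely equivalent to the realization of the tower $\sem{\Gamma}_n$.
\end{theorem}
\begin{proof}
By Lemma \ref{lem:henkin} it suffices to verify this in a well-pointed model $\MM$, for a closed value of the parameter of the simplicial interpretation. With the notation of Section \ref{sec:models}, the term $\sem{\Gamma}_n$ then denotes the interpretation of $\Gamma$ in $\KK$.

Replace the finitely many axioms used in forming $\Gamma$ by variables. This gives a context $\Theta,\Gamma$ involving no constants other than $\U_i$ and $\El_i$ for $i<n$. By Theorem \ref{thm:categoricity} and Lemma \ref{lem:invariance}, the equivalence $\Phi$ takes its interpretation in $\KK$ to its interpretation in $\MM_n$.

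In both models $\Theta$ is contractible, because it consists of inhabited propositions. So $\Phi$ takes $\sem{\Gamma}_n$ to a tower equivalent to $\Gamma$. Since $\Phi$ is given by $\R$, this is the claim.
\end{proof}

In particular, the homotopy type of $\sem{A}_n$ is independent of $n$ and of the choices made. Say that $\ZZ$ proves that $A$ \emph{holds in the simplicial model} if it proves, for some sufficiently large $n$, that $\sem{A}_n$ is non-empty.

\begin{theorem}[Completeness]\label{thm:completeness}
For every closed type $A$ of $\TT$, the following are equivalent.
\begin{enumerate}
\item $\TT$ proves $\tr{A}$.
\item $\ZZ$ proves that $A$ holds in the simplicial model.
\end{enumerate}
\end{theorem}
\begin{proof}
A derivation of $\tr{A}$ involves finitely many universes. So (1) implies (2) by the soundness of the simplicial model, including Appendix A.

Conversely, a proof in $\ZZ$ that $\sem{A}_n$ is non-empty mentions only the constants $\kappa_0,\dots,\kappa_m$ for some $m\geq n$. It can be carried out in $\TT$, in the model $V_{m+1}$. The construction of $\sem{A}_n$ there agrees with the one in $V_{n+1}$. A vertex of $\sem{A}_n$ gives a point of $\R\sem{A}_n$, and so $\tr{A}$ follows from Theorem \ref{thm:reflection}.
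\end{proof}

\subsection*{Infinite coherence.}

The syntax of type theory and its simplicial interpretation can be formalized in set theory. So the reflection theorem gives an interpretation of the theory in its own universes, of the kind asked for in \cite{Shu14}, with correctness up to mere equivalence.

\begin{corollary}\label{cor:eval}
Let $\mathsf{Ty}_n$ be the set of codes of derivations of closed types involving only levels below $n$. Given a parameter for the simplicial interpretation, $\TT$ defines a function $\mathsf{eval}:\mathsf{Ty}_n\to\U_n$. For each such closed type $A$, it proves $\tr{\mathsf{eval}\ulcorner A\urcorner\simeq A}$.
\end{corollary}
\begin{proof}
Compose the formalized interpretation with $\R$.
\end{proof}

For each external $k$ one can write down the closed type $A_k$ of semisimplicial types in $\U_0$ with $k$ levels:
\[
A_0=1,\qquad A_1=\U_0,\qquad A_2=\textstyle\sum_{X:\U_0}(X\to X\to\U_0),\qquad\dots
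\]
The problem of defining semisimplicial types is to do so for variable $k$.

\begin{corollary}\label{cor:sst}
In $\TT$ there are closed terms
\[
\mathsf{SST}:\N\to\U_1,\qquad \textstyle\prod_{k:\N}\big(\mathsf{SST}(k+1)\to\mathsf{SST}(k)\big),
\]
such that for each numeral $k$, the theory proves that the tower
\[
\mathsf{SST}(k)\to\dots\to\mathsf{SST}(0)
\]
is merely equivalent to $A_k\to\dots\to A_0$.
\end{corollary}
\begin{proof}
Recall that an $m$-simplex of $\sem{\U_0}$ is an isomorphism class of Kan fibrations over $\Delta^m$ with well-ordered $\kappa_0$-small fibers \cite{KL21}. Define a simplicial set $X_k$ as follows. An $m$-simplex is an isomorphism class of Reedy fibrant semisimplicial objects over $\Delta^m$, in degrees below $k$, whose matching maps have well-ordered $\kappa_0$-small fibers.

This is a set-level definition of a tower of $1$-small simplicial sets, for variable $k$, and it involves no choices. The fiber of $X_{k+1}\to X_k$ at a diagram is the complex of maps from its $k$-th matching object to $\sem{\U_0}$. For a numeral $k$, that matching object interprets the type of boundaries of $k$-simplices, so $X_k\cong\sem{A_k}$ compatibly with the projections. Put $\mathsf{SST}(k)=\R X_k$ and apply Theorem \ref{thm:reflection}.
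\end{proof}

The type of all semisimplicial types is then the limit of this tower.

\begin{remark}
By Lemma \ref{lem:invariance}, the theory of a model depends only on its $\infty$-category and universes, and not on the choice between simplices and cubes. The Cartesian cubical model of \cite{Awo23} does not present spaces, but its equivariant refinement does \cite{ACCRS}. It is the latter that provides a cubical presentation of the homotopy theory axiomatized by $\TT$.
\end{remark}

\section*{Appendix A: The axioms in the simplicial model}

Axiom (U1) is Voevodsky's theorem, and (U2) and (U3) hold because the $\kappa_i$ are an increasing sequence of inaccessibles \cite{KL21}.

Each remaining axiom asserts a family of propositions. Such a family is interpreted as a Kan fibration whose fibers are empty or contractible. If all its fibers over vertices are non-empty, it is a trivial fibration and so has a section. It therefore suffices to check the axioms at vertices, where they become the following facts about Kan complexes.
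\begin{enumerate}
\item[(U4)] The empty set, the discrete set $\N$, and Kan replacements of homotopy pushouts have the required universal properties, and they do not leave the $\kappa_i$-small complexes.
\item[(AC)] A Kan fibration with non-empty fibers over a homotopically discrete complex has a section.
\item[(SC)] The set of vertices of a Kan complex meets every component.
\item[(WP)] A connected Kan complex with trivial homotopy groups is contractible.
\end{enumerate}
All of these are theorems of $\ZZ$.

\begin{thebibliography}{ACCRS24}

\bibitem[ACCRS24]{ACCRS} S.~Awodey, E.~Cavallo, T.~Coquand, E.~Riehl and C.~Sattler. The equivariant model structure on cartesian cubical sets. arXiv:2406.18497.

\bibitem[ACKS23]{ACKS} D.~Annenkov, P.~Capriotti, N.~Kraus and C.~Sattler. Two-level type theory and applications. \emph{Math. Struct. Comput. Sci.} 33, 2023.

\bibitem[AW09]{AW09} S.~Awodey and M.~A. Warren. Homotopy theoretic models of identity types. \emph{Math. Proc. Cambridge Philos. Soc.} 146, 2009.

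\bibitem[Awo23]{Awo23} S.~Awodey. Cartesian cubical model categories. arXiv:2305.00893.

\bibitem[BDH80]{BDH80} G.~Baumslag, E.~Dyer and A.~Heller. The topology of discrete groups. \emph{J. Pure Appl. Algebra} 16, 1980.

\bibitem[BdJR24]{BdJR} U.~Buchholtz, T.~de Jong and E.~Rijke. Epimorphisms and acyclic types in univalent foundations. arXiv:2401.14106.

\bibitem[BvDR18]{BvDR18} U.~Buchholtz, F.~van Doorn and E.~Rijke. Higher groups in homotopy type theory. \emph{LICS}, 2018.

\bibitem[Che25]{Che25} E.~M. Cherradi. Internal languages of locally cartesian closed $(\infty,1)$-categories. Preprint, 2025.

\bibitem[Cis19]{Cis19} D.-C. Cisinski. \emph{Higher Categories and Homotopical Algebra}. Cambridge University Press, 2019.

\bibitem[GK17]{GK17} D.~Gepner and J.~Kock. Univalence in locally cartesian closed $\infty$-categories. \emph{Forum Math.} 29, 2017.

\bibitem[IL26]{IL26} \emph{Homotopy type theory as the internal language of elementary $\infty$-toposes}. arXiv:2612.10708.

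\bibitem[Kap17]{Kap17} K.~Kapulkin. Locally cartesian closed quasi-categories from type theory. \emph{J. Topol.} 10, 2017.

\bibitem[KL18]{KL18} K.~Kapulkin and P.~L. Lumsdaine. The homotopy theory of type theories. \emph{Adv. Math.} 337, 2018.

\bibitem[KL21]{KL21} K.~Kapulkin and P.~L. Lumsdaine. The simplicial model of univalent foundations (after Voevodsky). \emph{J. Eur. Math. Soc.} 23, 2021.

\bibitem[KS23]{KS25} A.~Kolomatskaia and M.~Shulman. Displayed type theory and semi-simplicial types. arXiv:2311.18781.

\bibitem[KT76]{KT76} D.~M. Kan and W.~P. Thurston. Every connected space has the homology of a $K(\pi,1)$. \emph{Topology} 15, 1976.

\bibitem[Mau81]{Mau81} C.~R.~F. Maunder. A short proof of a theorem of Kan and Thurston. \emph{Bull. London Math. Soc.} 13, 1981.

\bibitem[NU22]{NU22} H.~K. Nguyen and T.~Uemura. $\infty$-type theories. arXiv:2205.00798.

\bibitem[Rez98]{Rez98} C.~Rezk. Fibrations and homotopy colimits of simplicial sheaves. arXiv:math/9811038.

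\bibitem[Rij17]{Rij17} E.~Rijke. The join construction. arXiv:1701.07538.

\bibitem[Rij18]{Rij19} E.~Rijke. \emph{Classifying Types}. PhD thesis, Carnegie Mellon University, 2018.

\bibitem[Seg68]{Seg68} G.~Segal. Classifying spaces and spectral sequences. \emph{Publ. Math. IH\'ES} 34, 1968.

\bibitem[Shu14]{Shu14} M.~Shulman. Homotopy type theory should eat itself (but so far, it's too big to swallow). Homotopy Type Theory blog, 2014.

\bibitem[Shu19]{Shu19} M.~Shulman. All $(\infty,1)$-toposes have strict univalent universes. arXiv:1904.07004.

\bibitem[SvDR20]{SvDR20} K.~Sojakova, F.~van Doorn and E.~Rijke. Sequential colimits in homotopy type theory. \emph{LICS}, 2020.

\bibitem[Uni13]{HoTT} The Univalent Foundations Program. \emph{Homotopy Type Theory: Univalent Foundations of Mathematics}. Institute for Advanced Study, 2013.

\bibitem[vD18]{vD18} F.~van Doorn. \emph{On the Formalization of Higher Inductive Types and Synthetic Homotopy Theory}. PhD thesis, Carnegie Mellon University, 2018.

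\bibitem[W\"ar24]{War24} D.~W\"arn. Path spaces of pushouts. arXiv:2402.12339.

\end{thebibliography}

\end{document}
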